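\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\wait}{\mathsf{wait}}
\newcommand{\flip}{\mathsf{flip}}

\begin{document}

\title{Robinson tilings and finite covers of almost linear diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
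We construct a closed manifold whose finite covers all have first Betti number zero, but which has covers of arbitrarily large degree $n$ with diameter at least $cn/\log n$ and Cheeger constant $O(\log n/n)$. This answers a question of Breuillard and Tointon, who showed that Galois covers of diameter $n^\eps$ force a positive virtual Betti number. The example is optimal up to a factor of $\log\log n$: we show that a single cover of diameter $Cn\log\log n/\log n$, Galois or not, does force a positive virtual Betti number. The fundamental group is built from a Robinson tiling and a Gray code, and we prove that all of its linear representations have finite image.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$, and let $\Lambda$ be a subgroup of finite index $n$. The \emph{Schreier graph} of $\Lambda$ has vertex set $\Gamma/\Lambda$, with an edge from $x$ to $sx$ for each $s\in S$. We write $\diam(\Gamma/\Lambda)$, $h(\Gamma/\Lambda)$ and $\lambda_1(\Gamma/\Lambda)$ for its diameter, its Cheeger constant and the first non-zero eigenvalue of its Laplacian. The obvious source of long, poorly expanding Schreier graphs is a homomorphism from a finite-index subgroup of $\Gamma$ onto $\Z$. In this paper we determine, up to a factor of $\log\log n$, how long a Schreier graph of a finitely presented group can be in the absence of such a homomorphism.

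For normal subgroups the answer is: not long at all. Lackenby \cite{lack-heegaard} proved that a finitely presented group virtually maps onto $\Z$ if it has normal subgroups of arbitrarily large index $n$ with $h=o(n^{-1/2})$. Using the structure theorem for approximate groups \cite{bgt}, Breuillard and Tointon \cite[\S1.3]{bt} weakened the hypothesis to $h=O(n^{-\eps})$, or to a diameter of at least $n^\eps$, for an arbitrary $\eps>0$. They deduced the corresponding statement for Galois covers of a compact manifold, and asked whether normality could be dispensed with, for groups and for manifolds.

For groups that are merely finitely generated it cannot: the Grigorchuk group is torsion, and has arbitrarily large Schreier graphs that are paths \cite{bg}. This example says nothing about manifolds, because every finitely presented group mapping onto the Grigorchuk group virtually maps onto $\Z$ (see \cite{bgh}, or Theorem \ref{thm:upper} below). The substance of the question therefore lies in the finitely presented case. Our first main result answers it negatively, for every $\eps<1$.

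\begin{theorem}[Long Schreier graphs without homology]\label{thm:main}
There are a finitely presented group $\Gamma$ and constants $c,C>0$ with the following properties.
\begin{enumerate}
\item Every finite-dimensional linear representation of $\Gamma$, over any field, has finite image. In particular, no finite-index subgroup of $\Gamma$ maps onto $\Z$.
\item For infinitely many $n$ there is a subgroup $\Lambda\le\Gamma$ of index $n$ such that
\[
\diam(\Gamma/\Lambda)\ge\frac{cn}{\log n},\qquad h(\Gamma/\Lambda)\le\frac{C\log n}{n},\qquad\lambda_1(\Gamma/\Lambda)\le C\left(\frac{\log n}{n}\right)^2.
\]
\end{enumerate}
\end{theorem}

No connected graph on $n$ vertices has diameter more than $n$ or Cheeger constant less than $2/n$. Our second main result shows that the logarithm in the diameter bound is essentially unavoidable.

\begin{theorem}[Longer Schreier graphs force homology]\label{thm:upper}
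Let $\Gamma$ be a finitely presented group with finite symmetric generating set $S$. There is $C=C(\Gamma,S)$ such that if some subgroup $\Lambda$ of index $n\ge3$ satisfies
\[
\diam(\Gamma/\Lambda)\ge\frac{Cn\log\log n}{\log n},
\]
then $\Gamma$ has a subgroup of index at most $n$ that maps onto $\Z$.
\end{theorem}

We have not closed the gap of $\log\log n$ between the two theorems.

\begin{remark*}
The subgroups in Theorem \ref{thm:main} can be made to form a nested tower at little cost. Intersecting the initial terms of a sufficiently sparse subsequence gives a descending chain with diameters at least $n/(\log n)^{1+o(1)}$.
\end{remark*}

\subsection{Covers of compact manifolds}
The geometric form of these results is as follows.

\begin{corollary}[Long covers with zero Betti number]\label{cor:manifold}
There is a closed Riemannian $4$-manifold $M$ such that $b_1(M')=0$ for every finite cover $M'$, and such that for infinitely many $n$ some connected cover $M'$ of degree $n$ satisfies
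\[
\diam(M')\gg\frac{n}{\log n},\qquad h(M')\ll\frac{\log n}{n},\qquad\lambda_1(M')\ll\left(\frac{\log n}{n}\right)^2.
\]
Conversely, if all finite covers of a closed connected manifold $M$ have $b_1=0$, then its connected covers of degree $n\ge3$ have diameter $O_M(n\log\log n/\log n)$.
\end{corollary}

\begin{proof}
Every finitely presented group is the fundamental group of a closed $4$-manifold. The diameter, Cheeger constant and first eigenvalue of a non-trivial finite cover of $M$ are comparable to those of the associated Schreier graph, with constants independent of the cover (see \cite{brooks,mantuano} and \cite[\S5]{bt}). Now apply Theorems \ref{thm:main} and \ref{thm:upper}.
\end{proof}

\subsection{Property $(\tau)$ and hyperbolic groups}
Replacing $\Lambda$ by its normal core can only decrease $\lambda_1$, so the group in Theorem \ref{thm:main} does not have property $(\tau)$. It is thus also a counterexample to the qualitative assertion that a finitely presented group without $(\tau)$ virtually maps onto $\Z$, which is discussed in \cite{lack-expanders}, \cite{button} and \cite[\S1.3]{bt}. Negative curvature does not help.

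\begin{corollary}\label{cor:hyperbolic}
There is a torsion-free hyperbolic group that satisfies Theorem \ref{thm:main} (2) and has no finite-index subgroup mapping onto $\Z$.
\end{corollary}

\begin{proof}
By a theorem of Ollivier and Wise \cite{ow}, every finitely presented group is a quotient $H/N$ with $H$ torsion-free hyperbolic and $N$ having property $(T)$. Apply this to $\Gamma$. The Schreier graphs of $\Gamma$ are Schreier graphs of $H$. If $H_0\le H$ has finite index then $H_0\cap N$ has property $(T)$, so every homomorphism $H_0\to\Z$ factors through a finite-index subgroup of $\Gamma$.
\end{proof}

\subsection{The method}
Our Schreier graphs are ten superimposed copies of a rectangle of height $m$ and width $m2^m$. The rectangle is tiled by a hierarchical pattern carrying an $m$-digit counter. Some generators of $\Gamma$ move one copy by one step, and the others permute the copies according to the nearby tiles. Locally the tiling cannot be continued around a torus, because of the hierarchy, or around a cylinder, because the counter would overflow. This removes the visible sources of homology.

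The difficulty is that a finite presentation only relates tiles that are close together. A representation of $\Gamma$ therefore gives a kind of non-commutative tiling, in which the labels of distant cells need not be simultaneously defined. We show that in a linear group every such object is a finite sum of genuine tilings. The main tool is Lemma \ref{lem:split}, which says that a label can be given a definite value as soon as it can be slid next to a set of labels that determine all the others.

Several ingredients are borrowed. The hierarchy is Robinson's \cite{robinson}, adapted so that it may stop at a finite level, and the counter is the reflected Gray code \cite[\S7.2.1.1]{knuth}. The permutations we use are of the kind that generate alternating full groups \cite{matui,nekrashevych}; see \cite{bo} for finitely presented covers of such groups in dimension one. Deriving commutation relations by means of spare indices is a standard device for Steinberg groups \cite{km}. We understand that finite presentations for groups of conditional permutations also underlie the recent construction of a finitely presented simple amenable group \cite{openai}, although we use no result of that work. Theorem \ref{thm:upper} is a quantitative form of the familiar pumping argument for one-dimensional shifts of finite type.

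\bigskip

Section \ref{sec:pump} contains the proof of Theorem \ref{thm:upper}. We describe the tilings in Section \ref{sec:tilings}, and in Section \ref{sec:group} we define $\Gamma$ and prove Theorem \ref{thm:main} (2). Section \ref{sec:controls} develops the calculus of non-commutative tilings, and Section \ref{sec:rigid} shows that they decompose into genuine ones. We deduce Theorem \ref{thm:main} (1) in Section \ref{sec:finite}.

\section{Cutting and regluing a long Schreier graph}\label{sec:pump}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix a presentation of $\Gamma$ on $S$ whose relators have length at most $\ell$, where $\ell\ge2$. We view the Schreier graph $X$ of $\Lambda$ as a directed graph with edges labelled by $S$. Write $D$ for its diameter, and let $f$ be the distance from an endpoint of a geodesic of length $D$. Since $D<n$, taking $C$ large forces $n$ and $D$ to be large.

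For $a\in\Z$, let the \emph{collar} $C_a$ be the labelled subgraph induced on $f^{-1}([a-\ell,a+\ell])$, equipped with the function $f-a$. Put $N=\lfloor D/3\ell\rfloor$. The collars with $a=3\ell,6\ell,\ldots,3N\ell$ are disjoint, so at least $N/2$ of them have at most
\[
t=\frac{2n}{N}\le\frac{12\ell}{C}\cdot\frac{\log n}{\log\log n}
\]
vertices. Such collars fall into at most $t(2\ell+1)^t(t+1)^{|S|t}$ isomorphism classes. If $C$ is large enough then this number is at most $n^{1/2}$, which is less than $N/2$. There is therefore an isomorphism $\theta:C_a\to C_b$ for some $a,b$ with $3\ell\le a\le b-3\ell$ and $b\le D$.

Take copies $Z_u$, $u\in\Z$, of the subgraph induced on $f^{-1}([a-\ell,b+\ell])$. Form a graph $Y$ by using $\theta$ to identify the collar $C_a$ of $Z_{u+1}$ with the collar $C_b$ of $Z_u$, for every $u$. The function equal to $f+u(b-a)$ on $Z_u$ is a well-defined height function on $Y$. It changes by at most $1$ along an edge, and each $Z_u$ is the subgraph induced by an interval of heights.

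Every vertex of $Y$ has a representative in some $Z_u$ with $a\le f<b$, so its ball of radius $\ell$ is isomorphic to a ball of radius $\ell$ in $X$. The edge labels therefore define an action of $\Gamma$ on $Y$. This action commutes with the free action of $\Z$ that shifts $u$, and $|Y/\Z|\le n$. Every vertex has a neighbour of smaller height, so every $\Gamma$-orbit in $Y$ is infinite. The stabiliser of a point of $Y/\Z$ thus has index at most $n$, and acts on the fibre above that point by an infinite group of translations.
\end{proof}

\section{The tilings}\label{sec:tilings}

By a \emph{line} we mean a line $x=u$ or $y=u$ in $\R^2$ with $u\in\Z$; we call $u$ its \emph{coordinate}. The lines divide the plane into vertices, unit edges and unit squares, and a \emph{cell} is an edge or a square. Let $P$ be the group generated by the reflections in all lines. It is a product of two infinite dihedral groups, and acts simply transitively on the squares. It is generated by the reflections in the four sides of $\sigma_0=[0,1]^2$, which we call \emph{basic}.

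For each $m=2^q$ with $q\ge1$ we define a \emph{tiling} $\tau_m$, that is to say a labelling of the cells. The labels come from a finite set that does not depend on $m$.

\subsection{The labels of the edges}
A line whose coordinate $u$ is divisible by $m$ is a \emph{fence}. Its \emph{type} is $u/m$ modulo $2$, and its edges are labelled only by this type. Any other line has a \emph{level} $i\in\{0,\ldots,q-1\}$, such that its coordinate is an odd multiple of $2^i$. The label of an edge on a line of level $i$ has four parts.
\begin{itemize}
\item Its \emph{arrow} is the unit vector along the edge that points to the nearest perpendicular line whose coordinate is a multiple of $2^{i+1}$.
\item It is \emph{thick} if that coordinate is an odd multiple of $2^{i+1}$, and \emph{thin} otherwise.
\item Its \emph{side} is the unit normal vector that points to the nearest parallel line whose coordinate is an odd multiple of $2^{i+1}$.
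\item It is \emph{starred} if $i=q-1$, and \emph{unstarred} otherwise.
\end{itemize}

\subsection{The labels of the squares}
Given a word $w\in\{0,1\}^m$, define its \emph{states} $s_1,\ldots,s_{m+1}$ by $s_1=\wait$ and
\begin{equation}\label{eq:states}
s_{i+1}=\begin{cases}
\flip&\text{if $s_i=\wait$ and $w_i=1$,}\\
w_i&\text{if $s_i=\flip$,}\\
s_i&\text{otherwise.}
\end{cases}
\end{equation}
Let $\alpha$ be the involution of $\{0,1\}^m$ that changes the first letter. Let $\beta$ be the involution that changes the letter following the first $1$, if there is such a letter. Thus $\beta$ changes $w_i$ if and only if $s_i=\flip$, and $\beta w=w$ if and only if $s_{m+1}\in\{\wait,\flip\}$.

\begin{lemma}[Gray code]\label{lem:gray}
For every $m\ge1$, the Schreier graph of $\langle\alpha,\beta\rangle$ on $\{0,1\}^m$ is a path with a $\beta$-loop at each end.
\end{lemma}

\begin{proof}
The map $\alpha$ has no fixed point, and $\beta$ fixes only $0^m$ and $0^{m-1}1$, so it is enough to check that the graph is connected. This is clear for $m=1$. The graph for $m+1$ is a double cover of the graph for $m$, and the loop at $0^{m-1}1$ lifts to an edge joining the two sheets.
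\end{proof}

Define words $w^c$, $c\in\Z$, by requiring that $w^0=0^m$, that $w^c=\alpha w^{c-1}$ for even $c$, and that $w^c=\beta w^{c-1}$ for odd $c$. The fences divide the plane into $m\times m$ \emph{blocks}, and we write the word $w^c$ in every block with $cm\le x\le(c+1)m$. To do so, number the rows of a block from $1$ to $m$, starting at its horizontal fence of type $0$. If the block has word $w$, then the label of a square in its $i$th row consists of
\begin{itemize}
\item its \emph{direction}, the vertical unit vector in which the row number increases;
\item its \emph{letter} $w_i$ and its \emph{state} $s_i$;
\item its first and second \emph{broadcasts}, $w_1$ and $s_{m+1}$.
\end{itemize}
This completes the definition of $\tau_m$. The group $P$ acts on labellings, transforming the vectors by its linear part. We write $\X$ for the union of the orbits $P\tau_m$.

A \emph{mirror} of a tiling in $\X$ is either a horizontal fence, or a vertical fence of type $1$ whose neighbouring squares have second broadcast $\wait$ or $\flip$.

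\begin{lemma}\label{lem:stab}
The stabiliser in $P$ of a tiling in $P\tau_m$ is generated by the reflections in its mirrors, and has a fundamental domain that is a rectangle of height $m$ and width $m2^m$.
\end{lemma}

\begin{proof}
We may assume that the tiling is $\tau_m$. By Lemma \ref{lem:gray}, the mirrors divide the plane into rectangles, each consisting of $2^m$ blocks with distinct words. A map $u\mapsto2cm-u$ preserves the multiples and the odd multiples of $2^j$ for each $j\le q$, so reflection in any fence preserves the labels of the edges. Reflection in a horizontal fence clearly preserves the labels of the squares. So does reflection in a mirror $x=cm$, since $w^c=w^{c-1}$ implies that $w^{c+j}=w^{c-1-j}$ for all $j$.

The reflections in the mirrors generate a group that is transitive on the rectangles. An element of the stabiliser that preserves a rectangle cannot exchange its horizontal sides, which have different types, or its end blocks, which have different words. It is therefore trivial.
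\end{proof}

\subsection{Local rules}
The \emph{window} at a square $\sigma$ is the set of cells in the closed $3\times3$ square centred on $\sigma$. A \emph{pattern at $\sigma$} is the restriction to this window of an element of $\X$. Call a vertex a \emph{cross} if it lies on no fence and its four arrows point away from it. The following rules can be read off from the definitions. Each concerns only the cells meeting one vertex, and so holds in every pattern containing those cells.

\begin{itemize}
\item[(T1)] Two consecutive edges of a line are either both on a fence, and then have the same type, or both not, and then have the same side and are both starred or both unstarred.
\item[(T2)] Every vertex with two odd coordinates is a cross. At a cross, all four edges are starred or none is, and an edge is thick if and only if its arrow equals the side of the perpendicular edges.
\item[(T3)] If the arrows of two collinear edges point to their common vertex, then these edges have the same thickness, and the other two edges at that vertex have the same label.
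\item[(T4)] In the situation of (T3), if the first two edges are starred then the other two lie on a fence, which has type $1$ if and only if the first two are thick. If the first two are unstarred and thick, then the other two are not on a fence, and their arrow is opposite to the side of the first two.
\item[(T5)] Two squares sharing a vertical edge that is not on a fence have the same label.
\item[(T6)] Two squares sharing a horizontal edge that is not on a fence have the same direction and broadcasts, and their states are related by \eqref{eq:states}. A square bordering a horizontal fence of type $0$ is directed away from it, has state $\wait$, and has first broadcast equal to its letter. A square bordering a horizontal fence of type $1$ is directed towards it, and its second broadcast is given by \eqref{eq:states}.
\item[(T7)] Two squares sharing an edge of a fence have different letters in exactly two cases: the fence is vertical of type $0$ and they border a horizontal fence of type $0$; or the fence is vertical of type $1$ and their state is $\flip$.
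\end{itemize}

\section{The group and its Schreier graphs}\label{sec:group}

Let $A=\Alt(10)$, acting on the set $[10]=\{1,\ldots,10\}$ of \emph{layers}, and let $W=P^{10}\rtimes A$. For $p\in P$ we write $p_i$ for the copy of $p$ in the $i$th factor, and we identify $p$ with the diagonal element $p_1\cdots p_{10}$, which commutes with $A$.

Call $U\subset\X$ \emph{local} if membership of $U$ depends only on the pattern at $\sigma_0$. For example, if $r$ is a basic reflection then the set $M(r)$ of tilings having the axis of $r$ as a mirror is local. Let $F$ be the finite group of functions $\X\to A$ that depend only on the pattern at $\sigma_0$. For local $U$ and $a\in A$, let $a_U\in F$ be the function equal to $a$ on $U$ and to $1$ elsewhere.

\begin{definition}
The group $\Gamma$ is the quotient of $W*F$ by the following relations, in which $a\in A$, $i\in[10]$, $U$ is local and $r$ is a basic reflection.
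\begin{itemize}
\item[(R1)] $a_\X=a$.
\item[(R2)] $ra_Ur^{-1}=a_{rU}$ whenever $rU$ is also local.
\item[(R3)] $r_i$ commutes with $a_U$ whenever $a$ fixes $i$.
\item[(R4)] $r_i$ commutes with $a_{M(r)}$.
\end{itemize}
\end{definition}

Since $W$ is finitely presented and $F$ is finite, $\Gamma$ is finitely presented. We take $S$ to consist of $F$ and the elements $r_i$ with $r$ basic.

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Let $W*F$ act on $\X\times[10]$ as follows. The element $p_i$ sends $(\omega,i)$ to $(p\omega,i)$ and fixes the other layers, $A$ permutes the layers, and $f\in F$ sends $(\omega,i)$ to $(\omega,f(\omega)i)$. The relations (R1)--(R3) plainly hold, and (R4) holds because $r$ fixes $M(r)$ pointwise. Thus $\Gamma$ acts, and $P\tau_m\times[10]$ is an orbit. By Lemma \ref{lem:stab} it has size $n=10m^22^m$.

Identify the tiling $p^{-1}\tau_m$ with the image of the square $p\sigma_0$ in the fundamental rectangle of Lemma \ref{lem:stab}. Since $pr\sigma_0$ is adjacent to $p\sigma_0$ when $r$ is basic, each element of $S$ changes the horizontal coordinate by at most $1$. This coordinate is equidistributed among
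\[
N=m2^m=\frac{n}{10m}\ge\frac{n}{10\log_2n}
\]
consecutive values. Hence the diameter is at least $N-1$. Cutting the rectangle in the middle gives $h=O(1/N)$, and using the centred horizontal coordinate as a test function gives $\lambda_1=O(1/N^2)$.
\end{proof}

\section{Non-commutative tilings}\label{sec:controls}

For the rest of the paper we fix a representation $\Gamma\to GL_d(\F)$, with image $G$, and denote elements of $\Gamma$ and their images by the same symbols. Our aim is to show that $G$ is finite. We write $[g,h]=ghg^{-1}h^{-1}$.

Let $\tA$ be the double cover of $A$, which is its universal central extension; see \cite[\S33]{aschbacher}. It acts on $G$ by conjugation through $A$. By a \emph{$3$-cycle} of $\tA$ we mean the lift of order $3$ of a $3$-cycle of $A$. These elements are all conjugate, and they generate $\tA$. We need two standard facts.
\begin{itemize}
\item If $I\subset[10]$ has size $5$ then the preimage $\tA_I$ of $\Alt(I)$ is isomorphic to $SL_2(\F_5)$. It is perfect, and no proper subgroup of it maps onto $\Alt(I)$.
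\item A finite power $\tA^k$ is perfect with trivial Schur multiplier. Consequently, every homomorphism from $\tA^k$ to a group $Q$ lifts uniquely to any central extension of $Q$.
\end{itemize}

For $|I|=5$, let $G_I\le G$ be generated by the elements $pa_Up^{-1}$ with $p\in P$, $a\in\Alt(I)$ and $U$ local.

\begin{lemma}\label{lem:layers}
The group $G_I$ commutes with $p_j$ for all $p\in P$ and $j\notin I$, and it commutes with $G_{[10]\setminus I}$.
\end{lemma}

\begin{proof}
By (R3), for $a\in\Alt(I)$ we have $pa_Up^{-1}=p_Ia_Up_I^{-1}$, where $p_I=\prod_{i\in I}p_i$. Both $p_I$ and $a_U$ commute with every $p'_j$ with $j\notin I$, and with every $b_V$ with $b\in\Alt([10]\setminus I)$.
\end{proof}

\subsection{Controls}
The following objects play the role of subsets of $\X$.

\begin{definition}[Control]
A \emph{control} is a homomorphism $e:\tA\to G$ such that $be(a)b^{-1}=e(bab^{-1})$ for all $a,b\in\tA$, and such that $e(\tA_I)\subset G_I$ whenever $|I|=5$. The trivial homomorphism is denoted by $0$.

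Two controls are \emph{orthogonal}, written $e\perp f$, if their images commute. The pointwise product of pairwise orthogonal controls is a control, which we call their \emph{sum}. We write $e\le f$ if $f(b)e(a)f(b)^{-1}=e(bab^{-1})$ for all $a,b$.
\end{definition}

For example, $a\mapsto a_U$ is a control for each local $U$, by (R1). The conjugate of a control by an element of $P$ is a control.

\begin{lemma}\label{lem:controls}
Let $e,f,g$ be controls.
\begin{enumerate}
\item If $e$ is a summand of $f$ then $e\le f$.
\item If $e\le f$ and $f\perp g$ then $e\perp g$.
\item If $e\le0$ then $e=0$. If $e\le f$ and $f\le e$ then $e=f$.
\item A family of pairwise orthogonal non-zero controls has at most $d^2$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), let $a,b$ be $3$-cycles, and choose $c\in\tA$ and $I$ such that $cac^{-1}\in\tA_I$ and $b\in\tA_{[10]\setminus I}$. Conjugation by $f(c)$ sends $e(a)$ to $e(cac^{-1})$ and fixes $g(b)$. The latter two elements commute by Lemma \ref{lem:layers}, and hence so do $e(a)$ and $g(b)$.

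If $e\le f$ then $[e(a),f(b)]=e([a,b])$, and if $f\le e$ then $[e(a),f(b)]=f([a,b])$. Since $\tA$ is perfect, (3) follows.

Finally, the image of a non-zero control is non-abelian. Given a sequence of pairwise orthogonal non-zero controls, the centralisers in $M_d(\F)$ of the first $j$ images therefore form a strictly decreasing sequence of subspaces. This gives (4).
\end{proof}

\subsection{Systems}
We can now say what a non-commutative tiling is.

\begin{definition}[System]
A \emph{system} $\phi$ assigns a control $\phi(\pi)$ to every pattern $\pi$ at every square, subject to two conditions.
\begin{itemize}
\item Distinct patterns at the same square have orthogonal controls.
\item Let $c$ be a cell and $\lambda$ a label. The sum of the $\phi(\pi)$, over the patterns $\pi$ at $\sigma$ that give $c$ the label $\lambda$, is the same for all squares $\sigma$ whose window contains $c$.
\end{itemize}
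The sum of the controls of all patterns at $\sigma$ is then independent of $\sigma$; we call it the \emph{unit} of $\phi$. We say that $\phi$ is the \emph{sum} of systems $\phi_1,\ldots,\phi_k$ if controls belonging to different $\phi_j$ are orthogonal, and each $\phi(\pi)$ is the sum of the $\phi_j(\pi)$.
\end{definition}

By Lemma \ref{lem:controls}, decomposing the summands of $\phi$ further gives another decomposition of $\phi$ as a sum. We always discard summands whose unit is $0$.

The \emph{standard system} $\phi_0$ is defined as follows. If $\pi$ is a pattern at $p\sigma_0$, and $V\subset\X$ is the set of tilings extending $\pi$, then
\[
\phi_0(\pi)(a)=p\,a_{p^{-1}V}\,p^{-1}.
\]
The squares whose window contains a given cell form a rectangle, so it suffices to check the second condition for adjacent squares $p\sigma_0$ and $pr\sigma_0$. There it is exactly (R2).

We need some vocabulary for reasoning about a system $\phi$ with non-zero unit. A \emph{variable} $v$ is a function of the label of one cell, for instance the arrow of an edge or the whole label of a square. Summing over labels, we obtain a control $\phi[v=\lambda]$ for each value $\lambda$. We say that $v$ is \emph{decided} if only one of these controls is non-zero.

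A pattern $\pi$ is \emph{possible} if $\phi(\pi)\ne0$. We say that $v$ is \emph{determined} by $v_1,\ldots,v_k$, where $k\ge0$, if there is a window containing the cells of all these variables such that, on the possible patterns in that window, $v$ is a function of $v_1,\ldots,v_k$. Two variables \emph{agree} if they take the same value on every possible pattern in some window. Two variables are \emph{equivalent} if they are joined by a chain in which consecutive variables determine one another. Finally, a non-empty set of variables is \emph{complete} if every variable can be reached from it by repeatedly adjoining variables determined by those already present.

\begin{lemma}\label{lem:local}
The following hold in any system with non-zero unit.
\begin{enumerate}
\item A variable is decided if and only if it is constant on the possible patterns in some, or equivalently every, window containing its cell.
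\item Equivalent variables have the same set of non-zero controls.
\item If a subgroup $N\le G$ contains the images of the controls of all variables in a complete set, then it contains the image of every $\phi(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:controls}, a sum of controls is $0$ only if all its summands are. This gives (1), and (2) is clear from the definition.

For a set $E$ of patterns in a fixed window, write $\phi(E)$ for the sum of their controls. Then
\[
[\phi(E)(a),\phi(E')(b)]=\phi(E\cap E')([a,b]).
\]
The family of those $E$ for which $\phi(E)$ takes values in $N$ is therefore closed under intersections. It is also closed under disjoint unions, and contains the set of all patterns and every set of impossible ones. It follows that if $N$ contains the images of the controls of $v_1,\ldots,v_k$, then it contains those of any variable they determine. This accounts for all variables, and a single pattern is an intersection of conditions on variables, so (3) follows.
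\end{proof}

A pattern that is possible in a summand of $\phi$ is possible in $\phi$. The properties of being decided, determined, in agreement, equivalent or complete are therefore inherited by summands.

Say that a variable is \emph{near} $v$ if its cell lies in a common window with the cell of a variable equivalent to $v$. The next lemma is our main tool.

\begin{lemma}[Splitting]\label{lem:split}
Suppose that the variables near $v$ form a complete set in the system $\phi$. Then $\phi$ is a finite sum of systems in which $v$ is decided, with a different value in each.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_k$ be the non-zero controls of $v$. If a window contains the cell of a variable equivalent to $v$, then by Lemma \ref{lem:local} (2) the control of each possible pattern in it is a summand of some $e_j$. Let $N_j$ be the group generated by the images of all the summands of $e_j$ that arise in this way. It is normalised by $A$ and contains the image of $e_j$, and $e_j(b)$ acts on it by conjugation as $b$ does. Two applications of Lemma \ref{lem:controls} (2) show that $N_j$ commutes with $N_l$ when $j\ne l$. Multiplication therefore defines a central extension
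\[
N_1\times\cdots\times N_k\longrightarrow N=N_1\cdots N_k.
\]

The group $N$ contains the images of the controls of all variables near $v$. By Lemma \ref{lem:local} (3) it contains the image of every $\phi(\pi)$. For each square $\sigma$, the controls of the patterns at $\sigma$ thus define a homomorphism from a finite power of $\tA$ to $N$. This lifts uniquely to $N_1\times\cdots\times N_k$, and we let $\phi_j(\pi):\tA\to N_j$ be the components of the lift.

We claim that each $\phi_j$ is a system. The images of the $\phi_j(\pi)$ for distinct patterns at $\sigma$ commute by construction. The identity $b\phi_j(\pi)(a)b^{-1}=\phi_j(\pi)(bab^{-1})$ and the compatibility between different windows follow from the same properties of $\phi$, because homomorphisms from $\tA$ have unique lifts. Moreover,
\[
\phi_j(\pi)([a,b])=[\phi_j(\pi)(a),e_j(b)]=[\phi(\pi)(a),e_j(b)],
\]
and this lies in $G_I$ when $a,b\in\tA_I$. As $\tA_I$ is perfect, $\phi_j(\pi)$ is a control, which proves the claim.

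Clearly $\phi$ is the sum of the $\phi_j$. The lift of $e_j$ has $e_j$ as its $j$th component and is trivial in the others. Hence $\phi_j$ has unit $e_j$, and $v$ is decided in $\phi_j$ with the value corresponding to $e_j$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

In this section we show that the standard system is made up of genuine tilings.

\begin{prop}\label{prop:rigid}
There are a finite set $\Omega\subset\X$ and pairwise orthogonal non-zero controls $x_\omega$, $\omega\in\Omega$, such that $\phi_0(\pi)$ is the sum of the $x_\omega$ with $\omega$ extending $\pi$, for every pattern $\pi$.
\end{prop}

We treat first the edges, following Robinson's induction on levels, and then the squares.

\subsection{Deciding the edges}
A \emph{grid of mesh $2^i$} is a set $\mathcal L$ of lines whose coordinates, in each of the two directions, form a coset of $2^i\Z$, with the lines in each direction designated alternately \emph{odd} and \emph{even}. We say that a system has \emph{depth $i$} if there is such a grid with the following properties.
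\begin{itemize}
\item[(a)] Every edge on a line outside $\mathcal L$ has a decided label, which is not that of a fence.
\item[(b)] At a vertex lying on exactly one line of $\mathcal L$, the labels of the two edges of that line agree.
\item[(c)] At an intersection of two odd lines, each of the four edges is decided to be off the fences and to have its arrow pointing away.
\end{itemize}
Every system has depth $0$, by (T2).

\begin{lemma}\label{lem:step}
A system of depth $i$ is a finite sum of systems, each of which either has depth $i+1$, or has all its edge labels decided and equal to those of a translate of $\tau_m$, where $m=2^{i+1}$.
\end{lemma}

\begin{proof}
By (b) and (c), it is decided that the odd lines are not fences and that their arrows point from the odd perpendicular lines towards the even ones. Thus (T3) applies wherever an odd line meets an even one.

We claim that the labels of all the edges on odd lines are equivalent. Consecutive labels on an odd line agree by (b), except where it meets another line of $\mathcal L$. Where it meets an even line, they determine one another by (T1) and (T3). Where it meets an odd line, each of the four labels determines the other three by (T1) and (T2). This proves the claim.

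Let $v$ be one of these labels. The variables near $v$ include the labels of all cells that touch an odd line, and they form a complete set. Indeed, edges outside $\mathcal L$ are decided by (a). An edge on an even line can be slid along that line until it touches an odd one, by (b). A square can be slid horizontally until it touches an odd line, without crossing a line of $\mathcal L$, by (a) and (T5). By Lemma \ref{lem:split} we may therefore pass to a summand in which all labels on odd lines are decided.

By (T1) and (T2), the odd lines are all starred or all unstarred. By (T2) and (T3), the stretch of an odd line between consecutive crosses is entirely thick or entirely thin, and the two cases alternate. It is thick precisely when the sides of the perpendicular odd lines at its ends point towards one another. Sides are constant along lines, so each even line is met by the odd lines only in thick edges or only in thin ones. Call it thick or thin accordingly. The thick and thin even lines alternate, and the side of each odd line points to its thick neighbour.

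Suppose that the odd lines are unstarred. Let $\mathcal L'$ be the grid of even lines, with the thick ones as its odd lines. It satisfies (a), and it satisfies (b) by (T3). If $z$ is an intersection of two thick lines, then the sides of the four nearest odd lines of $\mathcal L$ point towards $z$. By (T4) and (b), the four edges at $z$ are off the fences and point away from $z$. Thus $\mathcal L'$ satisfies (c), and the summand has depth $i+1$.

Suppose instead that the odd lines are starred. By (T4) and (b) the even lines are fences, of type $1$ if thick and type $0$ if thin, and all edge labels are decided. The analysis above applies to these decided labels at each of the depths $0,\ldots,i$ in turn, since the odd lines of a depth less than $i$ cannot be starred when the fences are $2^{i+1}$ apart. Placing the origin at an intersection of two fences of type $0$, we see that the odd lines at depth $j$ are the lines of level $j$, and that their labels are those of $\tau_m$.
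\end{proof}

\begin{lemma}\label{lem:depth}
If a summand of $\phi_0$ has depth $i$ then $2^i\le d^2$.
\end{lemma}

\begin{proof}
Let $x\ne0$ be the unit of the summand. The arrows along one of its odd horizontal lines are decided, and form a sequence of least period $2^{i+1}$. If $v$ is one of these arrows and $\lambda$ is its value, then $x\le\phi_0[v=\lambda]$.

Conjugate $x$ by the translations $(2u,0)\in P$ with $0\le u<2^i$. By the definition of $\phi_0$, the resulting controls satisfy the same inequalities for the shifted sequences of arrows. Any two of these sequences differ at some edge, and distinct values of a variable have orthogonal controls. The $2^i$ conjugates are therefore pairwise orthogonal by Lemma \ref{lem:controls} (2), and we conclude by Lemma \ref{lem:controls} (4).
\end{proof}

\subsection{Deciding the squares}
It is here that the broadcasts are needed, since letters in distant rows are never adjacent to one another.

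\begin{lemma}\label{lem:squares}
Suppose that the edge labels of a system are decided and equal to those of a translate of $\tau_m$. Then it is a finite sum of systems in each of which all labels are decided and form an element of $P\tau_m$.
\end{lemma}

\begin{proof}
The blocks and the numbering of their rows are now well defined, and the directions are decided by (T6). By (T5), the labels along one row of a block agree. By (T5) and (T6), each broadcast is equivalent to its copies throughout its block.

The letters of any one block form a complete set. Indeed, they determine its states one after another, and then its broadcasts, by (T6). The letters of the four neighbouring blocks then follow by (T7), and so on. These letters are all near the broadcasts of the block, so Lemma \ref{lem:split} applies to any broadcast.

We decide the letters one row at a time. Splitting along the first broadcast of some block decides its first letter, and hence by (T7) the first letter of every block. Suppose that the first $i$ letters of every block are decided, where $1\le i<m$. Then the states $s_1,\ldots,s_{i+1}$ are decided as well. By (T7), as we move horizontally from block to block, the prefix $w_1\cdots w_i$ is transformed alternately by the involutions $\alpha$ and $\beta$ of $\{0,1\}^i$. By Lemma \ref{lem:gray}, some block has prefix $0^{i-1}1$.

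In that block $s_{i+1}=\flip$. By \eqref{eq:states}, each of $s_{i+2},\ldots,s_{m+1}$ is then decided to lie in $\{0,1\}$, and consecutive terms of $w_{i+1},s_{i+2},\ldots,s_{m+1}$ agree. Splitting along the second broadcast of this block therefore decides its letter $w_{i+1}$. By (T7) this decides $w_{i+1}$ in every block, which completes the induction.

In each of the resulting summands all labels are decided. The words are constant vertically, and horizontally they follow the Gray code. The labelling is therefore a translate of $\tau_m$. Fences have even coordinates by (T2), so the translation belongs to $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
If the unit of $\phi_0$ is $0$, take $\Omega=\varnothing$. Otherwise apply Lemma \ref{lem:step} repeatedly, a process that terminates by Lemma \ref{lem:depth}, and then apply Lemma \ref{lem:squares}. This expresses $\phi_0$ as a finite sum of systems whose labels are decided and form elements of $\X$. These elements are distinct, because each splitting separates the values of a variable. Let $\Omega$ be the set of them, and let the $x_\omega$ be the units of the summands.
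\end{proof}

\section{Finiteness of linear quotients}\label{sec:finite}

We keep the notation of Proposition \ref{prop:rigid}. For every local $U$ we have
\begin{equation}\label{eq:atoms}
a_U=\prod_{\omega\in\Omega\cap U}x_\omega(a).
\end{equation}

\begin{lemma}\label{lem:atoms}
Let $\omega\in\Omega$ and $p\in P$.
\begin{enumerate}
\item We have $p\omega\in\Omega$ and $px_\omega p^{-1}=x_{p\omega}$.
\item If $a$ is a $3$-cycle, then $p_i$ commutes with $x_\omega(a)$ whenever $a$ fixes $i$ or $p$ fixes $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The control $y=px_\omega p^{-1}$ satisfies $y\le\phi_0(\pi)$ for every pattern $\pi$ of $p\omega$. By Lemma \ref{lem:controls} (2) it is orthogonal to $x_{\omega'}$ for every $\omega'\in\Omega$ other than $p\omega$. Taking $U=\X$ in \eqref{eq:atoms}, we see that $y\le x_{p\omega}$ if $p\omega\in\Omega$, and that $y\le0$ otherwise. The latter is impossible. The same argument applied to $p^{-1}$ gives $x_{p\omega}\le y$, and (1) follows from Lemma \ref{lem:controls} (3).

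If $a$ fixes $i$ then (2) follows from Lemma \ref{lem:layers}. For the other case, by Lemma \ref{lem:stab} we may assume that $p$ is the reflection in a mirror of $\omega$. Write $p=grg^{-1}$ with $g\in P$ and $r$ basic, so that $g^{-1}\omega\in M(r)$. The image of the control $e(b)=gb_{M(r)}g^{-1}$ commutes with $p_i$ by (R4), and $x_\omega\le e$ by (1) and \eqref{eq:atoms}. Choose $b$ such that $bab^{-1}$ fixes $i$. Then
\[
x_\omega(a)=e(b)^{-1}x_\omega(bab^{-1})e(b),
\]
and each factor on the right commutes with $p_i$.
\end{proof}

We now construct elements of $G$ that behave like $3$-cycles of the finite set $\Omega\times[10]$. Let $O\subset\Omega$ be a $P$-orbit. A \emph{section} of $O$ is a subset of $O\times[10]$ with one point in each layer. Given a section $s$, choose $\omega\in O$ and $\mathbf p\in P^{10}$ such that $s=\mathbf p(\{\omega\}\times[10])$, and put
\[
\psi_s(a)=\mathbf p\,x_\omega(a)\,\mathbf p^{-1}.
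\]
By Lemma \ref{lem:atoms}, the homomorphism $\psi_s:\tA\to G$ does not depend on these choices. Moreover, its value at the $3$-cycle $(i\,j\,k)$ depends only on the points $\xi,\eta,\zeta$ of $s$ in the layers $i,j,k$. We denote this value by $t(\xi,\eta,\zeta)$, and call it a \emph{triple} with \emph{support} $\{\xi,\eta,\zeta\}$. Conjugation by $W$ permutes the triples.

\begin{lemma}\label{lem:disjoint}
Triples with disjoint supports commute.
\end{lemma}

\begin{proof}
Let $t,t'$ be the two triples, and suppose first that they have at most one layer in common. Write $t=\mathbf px_\omega(a)\mathbf p^{-1}$ and $t'=\mathbf px_{\omega'}(b)\mathbf p^{-1}$ with the same $\mathbf p$. This is possible because, if there is a common layer $i$, we may take $(\omega,i)$ and $(\omega',i)$ to be the two points in it and the $i$th component of $\mathbf p$ to be trivial. In that case $\omega\ne\omega'$, so $x_\omega\perp x_{\omega'}$. If there is no common layer then $x_\omega(a)$ and $x_{\omega'}(b)$ commute by Lemma \ref{lem:layers}.

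In general, let $t'=t(\xi,\eta,\zeta)$, and choose points $\mu,\nu$ above the same orbit, in two layers used by neither triple. The five points lie on a section, so $t'$ belongs to the group generated by $t(\xi,\mu,\nu)$, $t(\eta,\mu,\nu)$ and $t(\zeta,\mu,\nu)$. Each of these commutes with $t$ by the first case.
\end{proof}

We shall use the following presentation, due to Vershik and Vsemirnov \cite[Theorem 1]{vv}. For $n\ge5$, the group $\Alt(n)$ is presented on the $3$-cycles $t_j=(j\ \,j+1\ \,j+2)$, $1\le j\le n-2$, by the relations
\begin{equation}\label{eq:vv}
t_j^3=(t_jt_{j+1})^2=1,\qquad t_jt_{j+1}^{-1}t_{j+2}=t_{j+2}t_j,\qquad t_jt_k=t_kt_j\quad(|j-k|>2).
\end{equation}
All that matters for us is that each relation either involves at most five consecutive points, or says that two disjoint $3$-cycles commute.

\begin{lemma}\label{lem:finite}
The group $E_O$ generated by the triples supported in $O\times[10]$ is finite.
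\end{lemma}

\begin{proof}
Let $z$ be the central involution of $\tA$. It lies in $\tA_I$ for every $I$ of size $5$, so $\psi_s(z)$ depends only on the points of $s$ in the layers of $I$. Any two sections of $O$ coincide with a third on $I$ and on its complement, respectively. Hence $z_O=\psi_s(z)$ is the same for all sections $s$ of $O$, and so is central in $E_O$. Modulo $z_O$, each $\psi_s$ factors through $A$.

Enumerate $O\times[10]$ as $\xi_1,\ldots,\xi_n$, in such a way that the layer of $\xi_j$ is congruent to $j$ modulo $10$, and put $t_j=t(\xi_j,\xi_{j+1},\xi_{j+2})$. Any ten consecutive points form a section. Together with Lemma \ref{lem:disjoint}, this shows that the $t_j$ satisfy the defining relations of $\Alt(n)$ modulo $z_O$. The group $E$ generated by $z_O$ and the $t_j$ is therefore finite. It contains every triple supported on ten consecutive points.

We show that $E$ contains every triple $t$ supported in $O\times[10]$, by induction on the sum of the indices in its support. Let $j$ be the largest of these indices. We may assume that $j>10$. Choose two points $\mu,\nu$ among $\xi_{j-9},\ldots,\xi_{j-1}$ in layers not used by $t$. These two points and the support of $t$ lie on a section. Conjugating $t$ by $t(\xi_j,\mu,\nu)\in E$ therefore gives a triple in which $\xi_j$ has been replaced by an earlier point. That triple lies in $E$ by induction, and hence so does $t$.
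\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
By Lemmas \ref{lem:disjoint} and \ref{lem:finite}, the group $E$ generated by all the triples is a product of finitely many commuting finite groups, and so is finite. It is normalised by $W$, and it contains the image of $F$ by \eqref{eq:atoms}. It is therefore normal in $G$.

The quotient $G/E$ is generated by the elements $r_i$ with $r$ basic. Since $A$ is trivial in this quotient, the image of $r_i$ does not depend on $i$. Elements of different factors of $P^{10}$ commute, so $G/E$ is generated by four commuting elements of order at most $2$. Thus $|G|\le16|E|$, and $G$ is finite.

Finally, suppose that a finite-index subgroup of $\Gamma$ maps onto $\Z$. Composing with $k\mapsto2^k$ and inducing to $\Gamma$ gives a finite-dimensional real representation with infinite image, which is a contradiction.
\end{proof}

\end{document}
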